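\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb, amsthm, amsmath}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\phi}{\varphi}
\newcommand{\co}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sm}{\mathcal{N}^+}
\newcommand{\PN}{\mathcal{P}_N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{\mathbf{1}}

\title{Cyclic analytic Toeplitz operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe all $\phi\in H^\infty$ for which the Toeplitz operator $T_\phi$
has a cyclic vector in $H^2$. The symbol must be univalent, and the only
further obstruction is an inequality between two harmonic measures.
For arbitrary $\phi$ we show that the spectral multiplicity of $T_\phi$ is
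$N$ or $N+1$, where $N$ is the essential valence of $\phi$ in the closed disc.
\end{abstract}

\maketitle
\sloppy

\section{Introduction and Main Results}

The simplest Toeplitz operators on the Hardy space $H^2$ of the unit disc $\D$
are the analytic ones, $T_\phi f=\phi f$ with $\phi\in H^\infty$. They are never
hypercyclic, but they may be {\it cyclic}: the system $\{\phi^kf\}_{k\ge0}$ may be
complete for some $f$. This forces $\phi$ to be univalent, so cyclicity is a
property of the domain $G=\phi(\D)$. By Walsh's theorem, $f=1$ is a cyclic vector
when $G$ is a Jordan domain. Cyclicity of this particular vector was studied further
in \cite{sar, cau, bou, ak}.

Which analytic Toeplitz operators have {\it some} cyclic vector is a different question.
It goes back to the 1970s (see \cite{wog, aks}) and, as far as we know, has remained open.
Akeroyd, Khavinson and Shapiro \cite{aks} treated crescents. They found that the
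answer depends on the shape of $G$ near the multiple boundary point, and that
$T_\phi$ may be cyclic although $1$ is not a cyclic vector. More generally, one asks
for the {\it spectral multiplicity} $\mu(T_\phi)$, the least number of vectors whose
orbits span a dense subspace. Solomyak and Volberg \cite{sv} computed it for symbols
analytic in a neighborhood of $\overline\D$. Related results of Solomyak \cite{sol},
which also require regular symbols, were applied to hypercyclicity in \cite{abcl};
see \cite{fgo} for an account.

Here we solve the cyclicity problem for all bounded symbols, and we find the
multiplicity up to one. These questions are suggested by work of Baranov and Lishanskii \cite{bl}.
They proved that the eigenvectors $q(z)/(z^N\Phi(z)-\lambda z^N)$, $\deg q<N$, of certain
Toeplitz operators are complete by passing to the system $\{z^jh^k\}$, where $h$ is
$N$-valent, and using polynomial approximation. Similar fractions appear here:
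to generate $H^2$ by the powers of $\phi$, we first capture the fractions
$q(z)/(\phi(z)-a)$. Uniform approximation, which needs a good boundary, is replaced
by approximation in the Smirnov class.
\medskip

Denote by $\omega_U^a$ the harmonic measure of a bounded domain $U$ at $a\in U$.
By Harnack's inequality, the existence of $C$ with $\omega_U\le C\omega_V$ does not
depend on the base points. A compactly supported probability measure $\nu$ is a
{\it Jensen measure} for $a$ if $s(a)\le\int s\,d\nu$ for all $s$ subharmonic in $\co$.

\begin{theorem}
\label{main}
Let $\phi\in H^\infty$ and $G=\phi(\D)$. Then $T_\phi$ is cyclic if and only if

$(a)$ $\phi$ is univalent in $\D$;

$(b)$ whenever $U$ is a bounded domain, $V\subset G$ is a domain and
$\omega_U\le C\omega_V$ for some $C$, we have $U\subset G$.

\noindent
For univalent $\phi$, condition $(b)$ is equivalent to

$(b')$ no point of $\co\setminus G$ has a Jensen measure $\nu$ with
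$\nu\le C\omega_G$ for some $C$.
\end{theorem}

Our second result concerns an arbitrary nonconstant $\phi\in H^\infty$, extended to the
unit circle $\T$ by radial limits. Its {\it essential valence} is
$$
N(\phi)=\min_E\,\sup_{\lambda\in\co}\#\{z\in\D\cup E:\ \phi(z)=\lambda\}.
$$
Here $E$ runs over the Borel subsets of $\T$ of full measure on which the radial limits
exist. Points of $\D$ are counted with multiplicities, and points of $E$ once.

\begin{theorem}
\label{main1}
Let $\phi\in H^\infty$ be nonconstant.
\smallskip
\\
1. We have $N(\phi)\le\mu(T_\phi)\le N(\phi)+1$. For each finite value of $N(\phi)$ both
possibilities occur.
\smallskip
\\
2. The multiplicity $\mu(T_\phi)$ is finite if and only if $\phi$ has bounded valence in $\D$.
\end{theorem}

Both theorems hold in $H^p$, $1\le p<\infty$, as well. For $N(\phi)=1$, Theorem \ref{main}
decides between the two possible multiplicities. For $N(\phi)\ge2$ we do not decide this.

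Comparison of harmonic measures as an obstruction comes from the work on crescents,
so the main point of Theorem \ref{main} is sufficiency. The usual duality for Jensen
measures \cite{gam} yields a subharmonic function, which has to be replaced by
$\log|P|$ with $P$ a polynomial. Approximation of this kind is classical \cite{yul},
but its error grows with the Riesz mass, which we cannot control. We avoid this loss by
induction over sublevel sets, based on Wolff's $\bar\partial$-estimate, and finish with
Thomson's theorem \cite{th}. The proof of Theorem \ref{main1} adapts Vitushkin's
localization scheme, with squares weighted by harmonic measure in the spirit of \cite{bis}.

\section{Preliminaries}

Let $m$ be normalized Lebesgue measure on $\T$, let $dA$ be area measure, and put
$\omega^z=\omega^z_\D$. We write $D(a,r)$ for discs and $\rho(z,w)=|z-w|/|1-\bar wz|$.
Let $\sigma$ be the image of $m$ under $\phi$. It has no atoms, and
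$\sigma=\omega_G^{\phi(0)}$ if $\phi$ is univalent. Put
$$
\|f\|_0=\int_\T\log(1+|f|)\,dm .
$$
Multiplication is continuous in the metric $\|f-g\|_0$. The Smirnov class $\Sm$ is
complete in this metric, and polynomials are dense in it. If $\sum\|h_k\|_0<\infty$, then
the outer function $w$ with $|w|=\prod(1+|h_k|)^{-1}$ satisfies
\begin{equation}
\label{outer}
|w|\le1,\qquad |wh_k|\le1\quad\text{for all }k .
\end{equation}

\begin{proposition}
\label{smir}
For $1\le p<\infty$, the multiplicity of $T_\phi$ on $H^p$ is the least $n$ for which there
are $f_1,\dots,f_n\in\Sm$ such that the sums $\sum P_j(\phi)f_j$, with $P_j$ polynomials, are
dense in $\Sm$.
\end{proposition}

\begin{proof}
Generators of $H^p$ generate $\Sm$. Conversely, choose such sums $g_{kl}$ with
$\|l(g_{kl}-z^k)\|_0\le2^{-k-l}$. Apply \eqref{outer} to the functions $f_j$ and
$l(g_{kl}-z^k)$. Then $wf_j\in H^\infty$ and $\|wg_{kl}-wz^k\|_\infty\le1/l$. By Beurling's
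theorem, the functions $wf_j$ generate $H^p$.
\end{proof}

\begin{proposition}
\label{low}
We have $\mu(T_\phi)\ge N(\phi)$.
\end{proposition}

\begin{proof}
Let $f_1,\dots,f_n$ generate $H^2$. For each $k$ choose sums $\sum P_j(\phi)f_j$ tending to
$z^k$ in $H^2$ and a.e. Let $E$ be a set of full measure on which all the radial limits exist
and all these sequences converge. Take $d$ solutions of $\phi(z)=\lambda$ in $\D\cup E$.
Let $Jf\in\co^d$ list the values of $f$ at them, including derivatives at multiple solutions.
Since $J(P(\phi)f)=P(\lambda)Jf$, every $J(z^k)$ lies in the span of $Jf_1,\dots,Jf_n$.
The vectors $J(z^k)$ span $\co^d$, so $d\le n$.
\end{proof}

Next we relate the two conditions of Theorem \ref{main}. Put
$p_\nu(w)=\int\log|w-\lambda|\,d\nu(\lambda)$. We use de la Vall\'ee Poussin's theorem
\cite[Theorem IV.4.5]{st}: if compactly supported positive measures $\nu_1,\nu_2$ have finite
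potentials and $p_{\nu_1}\ge p_{\nu_2}$ in $\co$, then $\nu_1\ge\nu_2$ on the set
$\{p_{\nu_1}=p_{\nu_2}\}$.

\begin{proposition}
\label{jen}
For univalent $\phi$, condition $(b)$ implies $(b')$.
\end{proposition}

\begin{proof}
Let $\nu\le C\sigma$ be a Jensen measure for $a\notin G$, and let $b=\phi(0)$.
Green functions are extended by zero, so that $g_G=p_\sigma-\log|\cdot-b|$ and $p_\sigma$ is
continuous. The upper semicontinuous functions $p_\nu$ and $p_{C\sigma-\nu}$ have a
continuous sum, so they are continuous too. The function $u=p_\nu-\log|\cdot-a|$ is
nonnegative. It is harmonic near infinity and tends to zero there, hence it vanishes near infinity.

Put $v=u-Cg_G$ and $V=\{v<0\}$. Then $b\in V\subset G$, and $v$ is harmonic in
$V\setminus\{b\}$ and zero on $\partial V$. Thus $V$ is connected and
$\max(-v,0)=Cg_V$, with the pole at $b$. Let $U$ be the component of $\{v>0\}$ containing $a$.
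It is bounded, and $v+\log|\cdot-a|$ is superharmonic in $U$. Hence $v\ge g_U$ in $U$, with the
pole at $a$. In particular, $U$ and $V$ are regular domains. Now
$$
\max(v,0)-g_U=v+Cg_V-g_U=p_{C\omega_V^b}-p_{\omega_U^a+C\sigma-\nu}
$$
is nonnegative in $\co$ and vanishes on $\partial U$. So $\omega_U^a\le C\omega_V^b$, although
$U\not\subset G$.
\end{proof}

The next three lemmas serve Theorem \ref{main}. The first is the only place in the
construction where the geometry of $G$ enters.

\begin{lemma}
\label{hol}
There are absolute constants $C$ and $\beta\in(0,1/2]$ with the following property. Let $\phi$ be
bounded and univalent, $r_0=\dist(\phi(0),\partial G)$, and let $u\ge0$ be continuous and
subharmonic in $\co$. Then there is $F\ge0$ on $\T$ with $\int F\,dm\le C\int u\,d\sigma$ such that
for a.e. $\zeta\in\T$
$$
\sup_{D(\phi(\zeta),tr)}u\le F(\zeta)+Ct^\beta\sup_{D(\phi(\zeta),r)}u,\qquad 0<r\le r_0,\quad 0<t<1 .
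$$
\end{lemma}

\begin{proof}
Put $F(\zeta)=16\sup_{0\le x<1}\big(\int\sqrt{u\circ\phi}\,d\omega^{x\zeta}\big)^2$. The bound on
$\int F\,dm$ is the maximal theorem in $L^2$. By Chebyshev's inequality,
$\omega^{x\zeta}(\{u\circ\phi>F(\zeta)\})\le1/4$ for all $x$.
Let $\lambda=\phi(\zeta)\in\partial G$, $v=(u-F(\zeta))^+$ and $M(r)=\sup_{D(\lambda,r)}v$.

By Beurling's projection theorem \cite[Chapter III]{gm}, there is an absolute $A>1$ with this property:
if a continuum joins $\lambda$ to $\partial D(\lambda,r)$, then in the complement of the continuum
the circle has harmonic measure at most $1/4$ at all points of $D(\lambda,r/A)$.
Apply this first to the complement of $G$. The maximum principle in $G\cap D(\lambda,r)$ gives
$v\le(\frac14+\frac14)M(r)$ at all points $\phi(x\zeta)\in D(\lambda,r/A)$. These points contain an arc joining
$\lambda$ to $\partial D(\lambda,r/A)$. A second application, to this arc, gives
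$M(r/A^2)\le\frac34M(r)$. It remains to iterate.
\end{proof}

\begin{lemma}
\label{atom}
Let $u$ be subharmonic in $\D$ and $0\le u\le n$, with $n$ large. Put $\eta=n^{-1/10}$. There are
$\Theta\in H^\infty$ and a function $\tilde u$ with
$u(z)\le\tilde u(z)\le\sup_{\rho(w,z)\le\eta}u(w)$ such that, for an absolute $C$,

$(i)$ $\log|\Theta|\le\tilde u+Cn^{3/5}$ in $\D$, and $\log|\Theta(0)|\ge\tilde u(0)-Cn^{3/5}$;

$(ii)$ if $s>\log|\Theta(0)|$, then $\tilde u\le s+Cn^{3/5}$ on the component of
$\{\log|\Theta|<s\}$ containing $0$.
\end{lemma}

\begin{proof}
In this proof distances, discs, gradients and area refer to the hyperbolic metric
$d=\operatorname{artanh}\rho$. Let $\tilde u$ be the invariant convolution of $u$ with a smooth
nonnegative radial bump of mass one supported in $\{\rho\le\eta\}$. Then $\tilde u$ is subharmonic, satisfies the
stated inequalities, and $|\nabla\tilde u|\le Cn/\eta$. Its Riesz measure $\tau$ has density at most
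$Cn/\eta^2=C\delta^{-2}$, where $\delta=n^{-3/5}$. With $g=\log(1/\rho)$ we have
$$
\tilde u=h-\int g(\cdot,w)\,d\tau(w),\qquad 0\le h\le n,\qquad \int g(\cdot,w)\,d\tau(w)\le n,
$$
where $h$ is harmonic.

Let $\Gamma_k$, $k\ge1$, be the circle of radius $k\delta$ about $0$. Project the part of $\tau$ in
$\{(k-1)\delta\le d(0,\cdot)<k\delta\}$ radially onto $\Gamma_k$, and call the result $\tau_k$.
Go once around $\Gamma_k$ and mark a point each time the accumulated mass reaches a positive integer.
The counting measure $\xi_k$ of the marked points satisfies $|\xi_k(I)-\tau_k(I)|\le2$ for every arc $I$.
Put $\xi=\sum\xi_k$ and $g_\delta=\min(g,\log(1/\delta))$. We claim that
\begin{equation}
\label{disc}
\Big|\int g_\delta(z,\cdot)\,d\xi-\int g(z,\cdot)\,d\tau\Big|\le C/\delta,\qquad z\in\D .
\end{equation}
First, $\int(g-g_\delta)\,d\tau\le C$. Second, moving $w$ by at most $\delta$ changes $g_\delta(z,w)$ by
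at most $C\delta g(z,w)$ if $\rho(z,w)\ge1/2$, and by at most $C\delta/\rho(z,w)$ otherwise.
So replacing $\tau$ by $\sum\tau_k$ costs at most $C\delta n+C/\delta\le C/\delta$.
Third, the superlevel sets of $g_\delta(z,\cdot)$ on $\Gamma_k$ are arcs. So replacing $\tau_k$ by $\xi_k$
costs at most
$$
2\max_{\Gamma_k}g_\delta(z,\cdot)=2\min\big(\log\coth|d(0,z)-k\delta|,\ \log(1/\delta)\big).
$$
The sum over $k$ is at most $C/\delta$, and \eqref{disc} follows.

In particular, the marked points are the zeros of a Blaschke product $B$. Take $\Theta$ with
$|\Theta|=|B|e^h$. By \eqref{disc}, $\log|\Theta|\le\tilde u+C/\delta$. Each disc of radius $2\delta$ contains at
most $C_0$ zeros, with $C_0\ge1$ absolute. Let $X$ be the union of the open discs of radius
$\delta/(4C_0)$ about the zeros. Then $0\notin X$, and the components of $X$ have diameter at most $\delta$.
Outside $X$ we have $\int(g-g_\delta)\,d\xi\le C$, whence $\log|\Theta|\ge\tilde u-C/\delta$ there.
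This proves $(i)$.

The component in $(ii)$ is connected and contains $0\notin X$. So each of its points is within
distance $\delta$ of one of its points outside $X$. Over this distance $\tilde u$ changes by at most
$Cn\delta/\eta\le C/\delta$, which gives $(ii)$.
\end{proof}

We need Wolff's theorem \cite[Chapter VIII, \S2]{gar}. Let $\alpha$ be smooth in $\overline\D$, and let
$(|\alpha|^2+|\partial\alpha|)\log(1/|z|)\,dA$ be a Carleson measure with constant $K\ge1$. Then
$\bar\partial b=\alpha$ has a solution, continuous in $\overline\D$, with $|b|\le CK$ on $\T$.
Recall also that $\Delta S\log(1/|z|)\,dA$ is a Carleson measure with constant $CK$ if $S$ is
subharmonic and $0\le S\le K$.

\begin{lemma}
\label{runge}
Let $\Theta$ be analytic in $\D$ with $|\Theta|\le e^n$, $n\ge1$. Let $W$ be a component of $\{|\Theta|<1\}$,
and let $f$ be analytic in $W$ with $|f|\le1$. Then there is $\tilde f\in H^\infty$ with
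$|\tilde f-f\one_W|\le Cn|\Theta|$ in $\D$, where $C$ is absolute.
\end{lemma}

\begin{proof}
Fix a smooth $\chi$, $0\le\chi\le1$, equal to $1$ on $[0,1/8]$ and to $0$ on $[1/4,\infty)$. The function
$f_0=\chi(|\Theta|^2)f\one_W$ is smooth in $\D$, and $|f_0-f\one_W|\le C|\Theta|$. We have
$\bar\partial f_0=\Theta\alpha$, where $\alpha=\chi'(|\Theta|^2)\overline{\Theta'}f\one_W$.
On the support of $\alpha$,
$$
|\alpha|^2+|\partial\alpha|\le C(|\Theta'|^2+|f'|^2).
$$
Put $\kappa=\chi(|\Theta|^2/2)$, which equals $1$ on this support. In $W$ we have
$\Delta(\kappa^2|f|^2)\ge2\kappa^2|f'|^2-C|\Theta'|^2$ and $\Delta\log(1+|\Theta|^2)\ge|\Theta'|^2$.
So, for suitable absolute $C_1,C_2$, the function
$$
S=C_1\kappa^2|f|^2\one_W+C_2\log(1+|\Theta|^2)
$$
satisfies $0\le S\le Cn$ and $\Delta S\ge|\alpha|^2+|\partial\alpha|$ in $\D$.

For $r<1$, Wolff's theorem gives $b_r$ with $\bar\partial b_r=r\alpha(r\cdot)$ and $|b_r|\le Cn$ on $\T$.
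Since $\Delta b_r=4r^2(\partial\alpha)(r\cdot)$, the function $|b_r|+4S(r\cdot)$ is subharmonic. Hence
$|b_r|\le Cn$ in all of $\D$. The functions $f_0(r\cdot)-\Theta(r\cdot)b_r$ are analytic and uniformly
bounded. Let $\tilde f$ be one of their limit points as $r\to1$.
\end{proof}

The last two lemmas serve Theorem \ref{main1}. Put $\Delta_z=\{w:\rho(w,z)<1/4\}$.

\begin{lemma}
\label{shal}
Let $\phi\in H^\infty$ be at most $N$-valent, $\phi(z)\in D(x,t)$ and $L\ge2$. If the component of
$\phi^{-1}(D(x,t))$ containing $z$ does not lie in $\Delta_z$, then
$\omega^z(\{|\phi-x|>Lt\})\le CN/\log L$.
\end{lemma}

\begin{proof}
We may assume that $z=0$. The function $v=\min(1,\log^+(|\phi-x|/t)/\log L)$ has Dirichlet integral
$\mathcal D(v)\le2\pi N/\log L$. It has a zero on every circle $|w|=r<1/4$. Hence
$v^2\le C\mathcal D(v)$ on one of these circles with $r>1/8$. Integrating along the radii, we get
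$\int_\T v^2\,dm\le C\mathcal D(v)$.
\end{proof}

\begin{lemma}
\label{univ}
Let $\phi\in H^\infty$ be nonconstant and injective on a Borel set $E\subset\T$. Suppose that all preimages
of $\phi(E)$ in $\D$ lie in $\{|z|\le r_1\}$, $r_1<1$. Then for some $r_2<1$ the function $\phi$ is injective on
$$
U(E)=\{z:\ r_2<|z|<1,\ \omega^z(E)>2/3\}.
$$
\end{lemma}

\begin{proof}
We use the conformal invariance of Brownian motion, and the fact that Brownian and radial limits
of $\phi$ agree almost surely \cite{bass}. Choose $r_2$ so that Brownian motion from $\{|z|>r_2\}$ meets
$\{|z|\le r_1\}$ before $\T$ with probability less than $1/6$.

Suppose that $\phi(z_1)=\phi(z_2)$ for distinct $z_1,z_2\in U(E)$. By the open mapping theorem, we may
assume that this is not a critical value. A planar Brownian path from $\phi(z_1)$ almost surely avoids the
critical values. Let $Z_i$ be its maximal lift starting at $z_i$, with lifetime $t_i$. Each $Z_i$ is a
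time-changed Brownian motion in $\D$. With probability greater than $1/2$ it stays in $\{|z|>r_1\}$ and
ends at a point $\zeta_i\in E$. So this happens for both lifts with positive probability.

On that event $t_1<t_2$ is impossible, because $Z_2(t_1)$ would be a preimage of $\phi(\zeta_1)$.
By symmetry $t_1=t_2$. Thus $\phi(\zeta_1)=\phi(\zeta_2)$, and so $\zeta_1=\zeta_2$. But, up to time $\min(t_1,t_2)$, the difference $Z_1-Z_2$ is locally a
nonvanishing analytic function of the path. Hence $\log|Z_1-Z_2|$ is a local martingale bounded above, and
it has a finite limit almost surely. This is a contradiction.
\end{proof}

\section{Proofs of main results}

We begin with the easy half of Theorem \ref{main}.
\medskip
\\
{\it Proof of necessity in Theorem \ref{main}.}
Let $f$ be a cyclic vector. Proposition \ref{low} gives $(a)$. Let $\omega_U\le C\omega_V$, $V\subset G$ and
$a\in U$. For every continuous subharmonic $s\ge0$ in a neighborhood of $\overline U\cup\overline G$,
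\begin{equation}
\label{sub}
s(a)\le\int s\,d\omega_U^a\le C\int s\,d\omega_V\le C'\int s\,d\sigma .
\end{equation}
The last step holds because the harmonic extension of $s|_{\partial G}$ majorizes $s$ in $G$.
Taking $s=\log^+|P|$ with $P$ a polynomial, we get
$$
\log|P(a)|\le C'\Big(\|P(\phi)f\|_2+\int_\T\log^+(1/|f|)\,dm\Big).
$$
So $P(\phi)f\mapsto P(a)$ extends to a nonzero bounded functional on $H^2$, which annihilates
$(\phi-a)H^2$. Thus $\phi-a$ is not outer. A univalent function has no singular inner factor
\cite[Theorem 3.17]{dur}, so $a\in G$. This proves $(b)$.
\qed
\medskip

By Proposition \ref{jen}, it remains to deduce cyclicity from $(a)$ and $(b')$. The main step is the
following proposition. For $a\notin G$ it says that the fraction $1/(\phi-a)$ is the limit in $\Sm$ of
polynomials in $\phi$, namely of the functions $(1-P(\phi))/(\phi-a)$.

\begin{proposition}
\label{key}
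Let $\phi$ be bounded and univalent. Suppose that $a$ has no Jensen measure dominated by a multiple of $\sigma$.
Then there are polynomials $P$ with $P(a)=1$ and $\|P(\phi)\|_0$ arbitrarily small.
\end{proposition}

\begin{proof}
{\it Step 1: a subharmonic function.}
Let $\mathcal K$ be the cone of continuous subharmonic functions $s$ on $\co$ with $s(a)\ge0$.
Then $\mathcal K+L^1_+(\sigma)$ is dense in the real space $L^1(\sigma)$. Otherwise the Hahn--Banach theorem
gives a bounded $h\ge0$ with $\int h\,d\sigma=1$ and $\int sh\,d\sigma\ge0$ on $\mathcal K$, and $h\sigma$ is a
Jensen measure for $a$. Approximate a large negative constant $-M_0$ by elements of this cone, and put
$u=(s+M_0)^+$. We obtain continuous subharmonic functions $u\ge0$ with $M=u(a)$ arbitrarily large and
$\int u\,d\sigma$ arbitrarily small. Fix such a $u$, and take $F$ and $\beta$ from Lemma \ref{hol}.
\smallskip

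{\it Step 2: sublevel sets.}
Fix an open disc $B\supset\overline G\cup\{a\}$. The constants below, and the meaning of ``$M$ is large'', depend
only on $\phi$ and $B$. Put $\gamma=\beta/20$ and, for $j\ge1$,
$$
n_j=2^jM,\qquad d_j=n_j^{1-\gamma},\qquad \theta_j=1+\sum_{i=1}^jn_i^{-\gamma}\le2 .
$$
Let $W_j$ be the component of $\{\lambda\in B:u(\lambda)<n_j\}$ containing $a$. It is simply connected by the
maximum principle, and $W_j=B$ for large $j$. Map $W_j$ conformally onto $\D$, sending $a$ to $0$, and apply
Lemma \ref{atom} to $\theta_ju$ with $n=2n_j$. We get $\Theta_j\in H^\infty(W_j)$ and a function $u_j$ with
$\theta_ju\le u_j\le\theta_jn_j$ on $W_j$. With $e_j=Cn_j^{1-2\gamma}$ they satisfy:

(A) $\log|\Theta_j|\le u_j+e_j$ and $\log|\Theta_j(a)|\ge u_j(a)-e_j$;

(B) $u_j\le s+e_j$ on the component of $\{\log|\Theta_j|<s\}$ containing $a$;

(C) $u_j(\phi(\zeta))\le2F(\zeta)+e_j$ for a.e. $\zeta$ such that $\phi(\zeta)\in W_j$.

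\noindent
To check (C), let $\lambda=\phi(\zeta)$ and $r=\min(r_0,\dist(\lambda,\partial W_j))$. By Koebe's theorem, the
pseudohyperbolic disc of radius $\eta=(2n_j)^{-1/10}$ about $\lambda$ lies in $D(\lambda,C\eta r)$. Since $u\le n_j$ on
$D(\lambda,r)$, Lemma \ref{hol} applies and gives (C). Note that $e_j/d_j\to0$ uniformly in $j$ as $M\to\infty$.
\smallskip

{\it Step 3: induction.}
Let $J$ be the largest $j$ with $u_j(a)\ge d_j/10$. It exists, since $u_1(a)\ge n_1/2$ and
$u_j\le2\sup_Bu$. For $j\ge J$ we construct functions $f_j$ analytic in $W_j$ with
\begin{equation}
\label{size}
|f_j|\le\exp(\theta_jn_j).
\end{equation}
Put $f_J=\Theta_J/\Theta_J(a)$. By (A), for large $M$,
\begin{equation}
\label{start}
f_J(a)=1,\qquad |f_J|\le\exp(u_J-d_J/20),
\end{equation}
and \eqref{size} holds for $j=J$.

Let $j>J$ and $s=\theta_jn_{j-1}-2e_j$. Then $\log|\Theta_j(a)|\le d_j/10+e_j<s$. Let $W$ be the component of
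$\{\log|\Theta_j|<s\}$ containing $a$. By (B) we have $u<n_{j-1}$ on $W$, so $W\subset W_{j-1}$.
Apply Lemma \ref{runge} in $W_j$ to $e^{-s}\Theta_j$ and $\exp(-\theta_{j-1}n_{j-1})f_{j-1}$. Since
$\theta_{j-1}n_{j-1}-s=-d_j/2+2e_j$, we get $f_j$ analytic in $W_j$ with
\begin{equation}
\label{step}
|f_j-f_{j-1}\one_W|\le Cn_je^{-d_j/2+2e_j}|\Theta_j|\le\exp(u_j-d_j/3).
\end{equation}
This implies \eqref{size} and completes the induction.

Put $\kappa=\sum_{j\ge1}e^{-d_j/30}$, so that $\kappa\to0$ as $M\to\infty$. Take $j\ge J$ with $W_j=B$.
We sum the estimates \eqref{start} and \eqref{step}, using $u_i(a)<d_i/10$ for $i>J$ at the point $a$, and
(C) at the points $\phi(\zeta)$. This gives
$$
|f_j(a)-1|\le\kappa,\qquad |f_j(\phi)|\le\kappa e^{2F}\quad\text{a.e. on }\T .
$$
A Taylor polynomial of $f_j$, normalized at $a$, is a polynomial $P$ with $P(a)=1$ and
$|P(\phi)|\le3\kappa e^{2F}$. Hence $\|P(\phi)\|_0\le3\kappa+C\int u\,d\sigma$.
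\end{proof}

Recall the irreducible case of Thomson's theorem \cite{th}. Let $P^2(\nu)$ be the closure of the polynomials in
$L^2(\nu)$, where $\nu$ is a compactly supported positive measure. Suppose that $P^2(\nu)\ne L^2(\nu)$ and that
$P^2(\nu)$ contains no nontrivial characteristic function. Let $\Omega$ be the open set of points near which
the evaluations of polynomials are uniformly bounded in the norm of $L^2(\nu)$. Then the evaluation map
$f\mapsto\hat f$ takes $P^2(\nu)\cap L^\infty(\nu)$ onto $H^\infty(\Omega)$.
\medskip
\\
{\it Proof of sufficiency in Theorem \ref{main}.}
Assume $(a)$ and $(b')$, and let $\{a_k\}$ be dense in $\co\setminus G$. By Proposition \ref{key} there are
polynomials with $P_{kl}(a_k)=1$ and $\|lP_{kl}(\phi)\|_0\le2^{-k-l}$. By \eqref{outer} there is a bounded outer
function $w$ with $|wP_{kl}(\phi)|\le1/l$. Let $\nu$ be the image of $|w|^2m$ under $\phi$.

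The map $f\mapsto w\cdot f\circ\phi$ is an isometry of $P^2(\nu)$ onto the closed span $\mathcal M$ of
$\{w\phi^k\}$ in $H^2$. A nonzero function in $H^2$ cannot vanish on a set of positive measure, so Thomson's
theorem applies. Also $G\subset\Omega$, and the image of $f$ takes the value $w(z)\hat f(\phi(z))$ at $z\in\D$.
No $a_k$ belongs to $\Omega$, and $\Omega$ is open, so $\Omega=G$. Taking $\hat f=(\phi^{-1})^k$, we see that
$wz^k\in\mathcal M$ for all $k$. By Beurling's theorem, $w$ is a cyclic vector.
\qed
\medskip

We turn to Theorem \ref{main1}. Let $N=N(\phi)<\infty$, and let $\PN$ be the space of polynomials of degree
less than $N$, with the supremum norm on $\D$. By a {\it fraction with nodes} $a_l$ we mean a finite sum
$$
R(z)=q_0(z)+\sum_l\frac{q_l(z)}{\phi(z)-a_l},\qquad q_l\in\PN .
$$
Let $Z_0$ consist of the critical values of $\phi$ and of the points $a$ for which $\phi-a$ has a singular inner
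factor. This set has zero area, by Rudin's extension of Frostman's theorem \cite{rud}.

\begin{proposition}
\label{key1}
Let $g\in\Sm$, $\eps>0$, and let $Z\supset Z_0$ have zero area. There is a fraction $R$ with nodes outside $Z$
such that $\|g-R\|_0<\eps$ and $\sum(1-|z|)<\eps$, the sum being taken over the poles of $R$ in $\D$.
\end{proposition}

\begin{proof}
We may assume that $g$ is a polynomial. For $\xi\in\overline\D^N$ let $I_\xi\in\PN$ be the remainder of $g$
modulo $\prod(z-\xi_i)$. It is a symmetric polynomial function of $\xi$. We shall choose, in this order, large $L$
and $L'\ge100L$, and small $\eps_1$, $\eps_2$ and $\delta$. The constants $C$ depend only on $g$ and $N$.
\smallskip

{\it Step 1: local interpolation.}
Take a set of full measure which realizes $N(\phi)$, enumerate the preimages by Borel functions, and apply
Lusin's theorem to $\sigma$. We get a compact $E\subset\T$ with $m(\T\setminus E)<\eps_1$ such that $S=\phi(E)$
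contains no critical values and is a finite disjoint union of compact sets $S_j$ of the following kind.
The preimages of $\lambda\in S_j$ in $\D\cup E$ are $N_j\le N$ distinct points $\xi_i(\lambda)$, and each $\xi_i$ maps
$S_j$ continuously into $\D$ or into $\T$. Completing by zeros, we get a continuous map $\xi:S\to\overline\D^N$.
If $\xi_i(S_j)\subset\T$, let $U_{ij}=U(\xi_i(S_j))$ be the set from Lemma \ref{univ}.

For $x\in\delta(\mathbb Z+i\mathbb Z)$ put $D_x=D(x,\delta)$. An {\it island} over a disc is a component of its preimage
which is relatively compact in $\D$; it is mapped properly onto the disc. We select some islands over $D_x$ and
define an $N$-tuple $\xi^x(\lambda)$, $\lambda\in D_x$, as follows.

If $\dist(x,S)>L'\delta$, select all islands. Let $\xi^x(\lambda)$ list the preimages of $\lambda$ in them, completed by zeros.

Otherwise let $\lambda_x\in S_j$ be a point of $S$ nearest to $x$, and consider each $i\le N_j$.
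If $\xi_i(\lambda_x)\in\D$, select the image of $D_x$ under the branch of $\phi^{-1}$ through this point.
If $\xi_i(\lambda_x)\in\T$, select an island contained in $U_{ij}\cap D(\xi_i(\lambda_x),\eps_2)$, provided there is one.
By Lemma \ref{univ} it is unique and covers $D_x$ once. Let $\xi^x_i(\lambda)$ be the preimage of $\lambda$ in the
selected island, or the constant $\xi_i(\lambda_x)$ if there is none. Complete by zeros again.

In both cases $c_x(\lambda)=I_{\xi^x(\lambda)}$ is analytic in $D_x$. Let $\{\chi_x\}$ be a smooth partition of unity
subordinate to $\{D_x\}$, with $|\nabla\chi_x|\le C/\delta$. Put
$$
c=\sum\chi_xc_x,\qquad k=\bar\partial c=\sum(\bar\partial\chi_x)\,c_x .
$$
These are $\PN$-valued functions, and $c=I_0$ near infinity. Since $\xi$ is uniformly continuous and
$\sum\bar\partial\chi_x=0$, for small $\delta$ we have
\begin{equation}
\label{k}
\|k\|\le C/\delta,\qquad \|k(a)\|\le C\eps_2/\delta\quad\text{if }\dist(a,S)\le L'\delta/2,
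\end{equation}
and $|c(\phi(\zeta))(\zeta)-g(\zeta)|\le C\eps_2$ for $\zeta\in E$.
\smallskip

{\it Step 2: possible poles.}
Let $z\in\D$ and $a=\phi(z)$, and suppose that $k(a)(z)\ne0$. We claim that, for small $\delta$,
\begin{equation}
\label{pole}
1-|z|\le\frac{C\,\sigma(D(a,2L\delta))}{\log L}+C\,m\big(\{|\phi-a|\le L''\delta\}\setminus E\big),
\end{equation}
where $L''$ depends only on $L'$ and $N$. We use two elementary bounds for $A\subset\T$:
$$
\omega^z(A)\le\frac{2m(A)}{1-|z|},\qquad
\omega^z(\T\setminus A)\ge\frac1C\min\Big(1,\frac{1-|z|}{m(A)}\Big)\quad\text{if }m(A)\le\frac12 .
$$

If $z$ lies in a selected island over $D_x$, then $c_x(a)(z)=g(z)$. So there is $x$ with $a\in D_x$ such that the
component $V\ni z$ of $\phi^{-1}(D_x)$ is not selected. If $V\not\subset\Delta_z$, then Lemma \ref{shal} and the second
bound show that $1-|z|$ is at most the first term in \eqref{pole}. Here $m(A)\le1/2$ for small $\delta$, as $\sigma$ has no atoms.

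Let $V\subset\Delta_z$. Then $V$ is an unselected island, so $\dist(x,S)\le L'\delta$. The component of
$\phi^{-1}(D(x,2L'\delta))$ containing $z$ is not an island. Indeed, otherwise it would contain a point
$\xi_i(\lambda_x)\in\D$, and $V$ would be selected. By Lemma \ref{shal}, the set $A=\{|\phi-a|\le L''\delta\}\subset\T$ satisfies
$\omega^z(A)\ge19/20$ for a suitable $L''$. If $\omega^z(A\setminus E)\ge1/20$, the first bound gives \eqref{pole}.

The remaining case $\omega^z(A\cap E)\ge9/10$ cannot occur. As $\delta\to0$, the set $A\cap E$ lies in arcs of length $o(1)$
about the points $\xi_i(\lambda_x)\in\T$, and these points are uniformly separated. So $z$ would be $o(1)$-close to one of
them, with $\omega^z(\xi_i(S_j))\ge5/6$. By Harnack's inequality, $\Delta_z\subset U_{ij}\cap D(\xi_i(\lambda_x),\eps_2)$,
and $V$ would be selected.
\smallskip

{\it Step 3: discretization.}
By the Cauchy--Pompeiu formula,
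$$
c(\lambda)=I_0+\frac1\pi\int\frac{k(a)}{\lambda-a}\,dA(a).
$$
Put $\psi(a)=\int_{\{|\phi-a|\le3L\delta\}}|\phi-a|^{-1}dm$, so that $\int\psi\,dA=6\pi L\delta$. Divide the plane into squares $Q$ of
side $L\delta$. In each $Q$ meeting the support of $k$, Carath\'eodory's theorem on convex hulls gives at most $4N+2$
points $a_l\in Q\setminus Z$ and weights $t_l\ge0$ such that $\sum t_l\Psi(a_l)=\int_Q\Psi\,dA$ for each of the functions
$\Psi(a)=1$, $k(a)$, $ak(a)$, $\psi(a)$. Summing over all squares, define
$$
R(z)=I_0(z)+\frac1\pi\sum_l\frac{t_l\,k(a_l)(z)}{\phi(z)-a_l}.
$$
Each square produces at most $C$ poles. They are simple and satisfy \eqref{pole}. Hence
$$
\sum(1-|z|)\le C/\log L+C(L')\eps_1 .
$$

Now compare the integral with the sum at $\lambda=\phi(\zeta)$. Two moments agree on each square. So a square whose centre is at
distance $d\ge2L\delta$ from $\lambda$ contributes an error of at most $C(L\delta)^4d^{-3}\sup_Q\|k\|$. By \eqref{k}, these errors
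sum to at most $CL$, and to at most $C(\eps_2L+L^2/L')$ if $\zeta\in E$. The remaining squares contribute at most
$$
C\sup_{D(\lambda,3L\delta)}\|k\|\cdot\Big(L\delta+\sum_{|\lambda-a_l|\le3L\delta}\frac{t_l}{|\lambda-a_l|}\Big).
$$
The integral of the last sum over $\T$ equals $\sum t_l\psi(a_l)\le6\pi L\delta$. Therefore
$\|g-R\|_{L^1(\T)}\le CL$ and $\|g-R\|_{L^1(E)}\le C(\eps_2L+L^2/L')$. Jensen's inequality on $\T\setminus E$ gives
$$
\|g-R\|_0\le C(\eps_2L+L^2/L')+\eps_1\log(1+CL/\eps_1).
$$
Choosing the parameters in the stated order makes both this bound and the sum over the poles less than $\eps$.
\end{proof}

\noindent
{\it Proof of Statement 1 of Theorem \ref{main1}.}
The lower bound is Proposition \ref{low}, and the examples are given in Section 4. For the upper bound we separate
distinct eigenvalues by a polynomial, as in the Godefroy--Shapiro criterion \cite{gs}.

For $b,f\in\Sm$ let $\mathcal M(b,f)$ be the set of all sums $\sum_{j<N}P_j(\phi)z^jb+P(\phi)f$. Fix a polynomial $g$ and
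$\eps>0$. The pairs $(b,f)$ with $\dist(g,\mathcal M(b,f))<\eps$ form an open subset of $\Sm\times\Sm$. By Baire's theorem and
Proposition \ref{smir}, it suffices to show that this subset is dense.

So let $b$ and $f$ be polynomials. After a small perturbation, $b$ has no zeros on $\T$, its zeros $z_l\in\D$ are simple,
the points $\phi(z_l)$ are distinct and lie outside $Z_0$, and $f(z_l)\ne0$. Since $\phi$ is at most $N$-valent, there is a
fraction $R_0$ with nodes $\phi(z_l)$ such that $g_1=f/b-R_0\in\Sm$. There is also a polynomial $P$ such that
$g_2=(g-P(\phi)f)/b\in H^\infty$.

Approximate $g_1,g_2$ by fractions $R_1,R_2$ from Proposition \ref{key1}, so that the nodes of $R_0$, $R_1$, $R_2$ form disjoint
sets. Let $B$ be the Blaschke product, with $B(0)>0$, whose zeros are the poles of $R_1$ and $R_2$. Then $B(0)$ is close to $1$,
so $B$ is close to $1$ in $H^2$. For small $t>0$ the functions
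$$
b'=Bb,\qquad f'=b'(R_0+R_1+tR_2)
$$
belong to $\Sm$ and are close to $b$ and $f$. Let $P_1$ be a polynomial equal to $1/t$ at the nodes of $R_2$ and to $0$ at the other
nodes. Then $P_1(\phi)f'-b'R_2\in\mathcal M(b',0)$. Hence $\mathcal M(b',f')$ contains $P(\phi)f'+b'R_2$, which is as close as we
wish to $P(\phi)f+bg_2=g$.
\qed
\medskip
\\
{\it Proof of Statement 2 of Theorem \ref{main1}.}
It suffices to show that $N(\phi)\le9v$ if $\phi$ is at most $v$-valent in $\D$. Take $k=8v+1$ disjoint closed arcs $I_i\subset\T$.
Let $\sigma_i$ be the image of $m|_{I_i}$ under $\phi$, and let $\tau$ be the minimum of the measures $\sigma_i$. We show that $\tau=0$.

Choose smooth functions $0\le\chi_i\le1$ with disjoint supports, equal to $1$ near $I_i$. Fix $\lambda$ and put
$s_T=\min(T,\log^+(1/|\phi-\lambda|))$. As $T\to\infty$, we have $\mathcal D(s_T)\le2\pi vT$ and $\int s_T\,dm=O(1)$. Also
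$\int_\D s_T^2\,dA=o(T)$ by dominated convergence. So for each $T$ some $i$ satisfies $\mathcal D(\chi_is_T)\le4\pi vT/k+o(T)$.
Beurling's inequality (see \cite{cm}), together with the Dirichlet principle, states that
$$
m\Big(\Big\{s-\int s\,dm\ge t\Big\}\Big)\le\exp\big(1-\pi t^2/\mathcal D(s)\big),\qquad t>0,
$$
for real $s$ with finite Dirichlet integral. It gives $\tau(D(\lambda,r))\le r^{k/(4v)-o(1)}=o(r^2)$, where $r=e^{-T}$.
This holds for every $\lambda$, so $\tau=0$.

Thus $\co$ splits into Borel sets $A_i$ with $\sigma_i(A_i)=0$. Remove from $\T$ the null sets $I_i\cap\phi^{-1}(A_i)$, for all
$k$-tuples of arcs with rational arguments of the endpoints. On what remains, $\phi$ takes no value $k$ times.
\qed

\section{Crescents}

Let us see how Theorem \ref{main} explains the role of the multiple boundary point, known from \cite{aks, sv}.
Let $G=\Omega\setminus\overline U$, where $U\subset\Omega$ are Jordan domains whose boundaries meet only at $0$ and are
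$C^2$-smooth elsewhere. Assume that near $0$ the domain $\Omega$ is a sector of opening less than $2\pi$, which $\partial U$ cuts
into three sectors of openings $\alpha_1,\alpha_0,\alpha_2$. The middle one belongs to $U$.

\begin{proposition}
For a conformal map $\phi$ of $\D$ onto $G$, the operator $T_\phi$ is cyclic if and only if
$\min(\alpha_1,\alpha_2)<\alpha_0$.
\end{proposition}

\begin{proof}
Near a corner of opening $\alpha$, harmonic measure has density comparable to $|\lambda|^{\pi/\alpha-1}$. So if
$\alpha_0\le\min(\alpha_1,\alpha_2)$, then $\omega_U\le C\omega_G$ and $(b)$ fails.

Let $\alpha_1<\alpha_0$, and suppose that $(b)$ fails for some domain $U'$. By \eqref{sub}, $U'$ lies in the polynomial hull
$\overline\Omega$ of $\overline G$. Hence $U'$ contains a point $a\in U$. Attach to $U$ a sector of the annulus $\{r<|\lambda|<2r\}$ which
crosses the corner $\alpha_1$ and extends a fixed angle beyond $\Omega$. Let $s$ be the Green function of the resulting domain, extended
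by zero, with the pole in the middle of the protruding part. Then $s$ is subharmonic near $\overline\Omega$, and $s\le C$ on $\overline\Omega$.
Hence $\int s\,d\sigma\le Cr^{\pi/\alpha_1}$. On the other hand, Harnack's inequality and the maximum principle in $U$ give
$s(a)\ge r^{\pi/\alpha_0}/C$. As $r\to0$, this contradicts \eqref{sub}.
\end{proof}

We can now give the examples for Theorem \ref{main1}. For $\phi=z^N$ we have $\mu(T_\phi)=N(\phi)=N$. Next, let $\psi$ map $\D$
conformally onto a crescent for which $T_\psi$ is not cyclic, and put $\phi(z)=\psi(z^N)$. Then $N(\phi)=N$, and $T_\phi$ is a direct sum
of $N$ copies of $T_\psi$. Suppose that the columns of an $N\times N$ matrix $F$ over $H^2$ generate this sum. Then every matrix over $H^2$
is a limit of matrices $F\,P(\psi)$, where $P$ has polynomial entries. Taking determinants, we see that $\det F$ generates $\Sm$.
This contradicts Proposition \ref{smir}, so $\mu(T_\phi)=N+1$.

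\section{Some open questions}

Three problems are left open by our method.
\medskip
\\
{\bf Question 1.} Let $N=N(\phi)\ge2$. When is $\mu(T_\phi)=N$? It is natural to look for a condition like $(b)$ on the open set
of values which $\phi$ takes $N$ times in $\D$. Our $N+1$ generators include $b,zb,\dots,z^{N-1}b$, where $b$ may have zeros.
This freedom is lost when only $N$ generators are allowed.
\medskip
\\
{\bf Question 2.} For which simply connected domains is multiplication by $z$ cyclic on the Bergman space? There a cyclic vector need
not belong to the Nevanlinna class, so the proof of necessity does not carry over.
\medskip
\\
{\bf Question 3.} Under conditions $(a)$ and $(b)$, which outer functions are cyclic vectors of $T_\phi$? The function constructed above
may be very small on parts of $\T$, and the proof gives no sharp bound on its size.

\end{document}
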